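\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\dt}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
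\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\title[The optimal uniform stability line]{The optimal uniform stability line for Cohen--Lenstra Hurwitz spaces, and secondary terms of moments over $\F_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $H$ be an abelian group of order prime to $6$. We prove that every component of the Cohen--Lenstra Hurwitz space of $H$ with $n$ branch points has the rational homology of configuration space in degree $i$ once $n\ge 2i+3$. For every $i\ge1$ this is the best bound that does not depend on $H$. The theorem also holds relative to any finite rack whose reduced structure group has order prime to $|H|$.

We deduce Ma's conjecture on the first homology of dihedral Hurwitz spaces. For all odd $H$ with $9\nmid|H|$ we also prove, up to an $\epsilon$ in the exponent, his conjectured asymptotic for Cohen--Lenstra moments over function fields, including the secondary term $q^{-n/6}$.
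\end{abstract}
\maketitle

\section{Introduction}

Ellenberg, Venkatesh and Westerland \cite{EVW} showed that the moments of class groups of quadratic function fields are governed by the homology of Hurwitz spaces $\Hur^c_n$, and that this homology stabilizes. Landesman and Levy \cite{LL} computed the stable homology, which gives the main term of each moment. The remainder depends on where stability begins: a stability line of slope $s$ gives an error $(q^n)^{-s/2+\epsilon}$ for large $q$.

The main theorem of Ma \cite[Theorem 1.2]{Ma} turns a finite computation of the homology of one Hurwitz space into a stability line for that space. For the moment attached to an odd abelian group $H$ of rank $r$, it gives the line
\[n\ge(2r+3)i+2r+2\]
\cite[Theorem 6.2]{Ma}. For finitely many $H$, computer calculations raise the slope to values between $1/4$ and $1/2$, with $1/2$ reached only for $H=\Z/7\Z$. On this evidence Ma conjectured that the remainder is $O(q^{-n/4})$, apart from a secondary term of size $q^{-n/6}$ when $3$ divides $|H|$ \cite[Conjecture 1.8]{Ma}.

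We replace these lines by a single one, which needs no computer calculation.
\begin{itemize}
\item If $3\nmid|H|$, every component has its stable homology for $n\ge2i+3$. As a uniform bound this is sharp in every degree $i\ge 1$.
\item If $3\mid|H|$, the homology of a component in this range depends only on the Sylow $3$-subgroup. When that subgroup is $\Z/3\Z$, we obtain the secondary term.
\end{itemize}

\subsection{Main homological theorem}
For a finite rack $c$, the space $\Hur_n^c$ is the cover of $\Conf_n$ given by the action of the braid group $B_n$ on $c^n$. The reduced structure group $G^0_c\subseteq\Aut(c)$ is generated by the maps $x\mapsto x^y$. For an abelian group $H$ of odd order, let $c_H$ be the conjugacy class of reflections in $H\rtimes\Z/2\Z$.

\begin{theorem}\label{thm:main}
Let $c_0$ be a finite rack, and let $H$ be an abelian group of order prime to $6|G^0_{c_0}|$. Let $Z$ be a connected component of $\Hur_n^{c_0\times c_H}$, with image $Z_0\subseteq\Hur^{c_0}_n$. Then
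\[H_i(Z,\Q)\longrightarrow H_i(Z_0,\Q)\]
is an isomorphism for $n\ge2i+3$.
\end{theorem}

We assume no stability for $c_0$, and the theorem applies equally in the unstable range of $\Hur^{c_0}_n$. For example, $\Hur_n^{c_{\Z/5\Z}}$ has ten components for $n\ge3$, so in our range the Betti numbers for $\Z/15\Z$ are ten times those for $\Z/3\Z$. This agrees with the tables of \cite{Ma}, where the first Betti numbers for $5\le n\le8$ are $120,110,90,70$ and $12,11,9,7$.

Taking $c_0$ to be a point gives the following. Here $B_n[m]$ is the kernel of the action of $B_n$ on $c_{\Z/m\Z}^n$, the level $m$ congruence subgroup.

\begin{corollary}\label{cor:line}
Let $|H|$ and $m$ be prime to $6$, and let $n\ge2i+3$.
\begin{enumerate}
\item[(a)] $H_i(Z,\Q)\cong H_i(\Conf_n,\Q)$ for every component $Z\subseteq\Hur_n^{c_H}$.
\item[(b)] If also $n\ge2\rk(H)+1$, then multiplication by $U=\sum_{g\in c_H}[g][g]$ is an isomorphism $H_i(\Hur_n^{c_H},\Q)\to H_i(\Hur_{n+2}^{c_H},\Q)$.
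\item[(c)] $H_i(B_n[m],\Q)\cong H_i(B_n,\Q)$.
\end{enumerate}
\end{corollary}

The case $i=1$ with $H$ cyclic is \cite[Conjecture 1.9]{Ma}.

\subsubsection{Optimality}
Neither the slope nor the intercept can be improved uniformly in $H$.

\begin{theorem}\label{thm:sharp}
For every $i\ge1$ and $n=2i+2$, the map $H_i(B_n[7],\Q)\to H_i(B_n,\Q)$ is not injective. Hence Corollary \ref{cor:line}(a) fails at $n=2i+2$ for $H=(\Z/7\Z)^n$.
\end{theorem}

We make no claim about the optimal slope for an individual $H$, which may exceed $1/2$.

\subsection{Arithmetic applications}
Let $H$ have odd order and let $q$ be prime to $2|H|$. Let $\E_n(H)$ be the average of $\#\Surj(\Cl(\OO_K),H)$ over the fields $K=\F_q(t)(\sqrt f)$ with $f$ monic and squarefree of degree $n$. Here $\OO_K$ is the integral closure of $\F_q[t]$. Put
\[\alpha_{n,H}=\begin{cases}|(\wedge^2H)[q-1]|&n\text{ odd},\\ |(\wedge^2H)[q-1]|/|H|&n\text{ even}.\end{cases}\]
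Write $H=H_3\times H'$, where $H_3$ is the Sylow $3$-subgroup.

\begin{theorem}\label{thm:compare}
For all $q$ prime to $2|H|$ and all $n\ge\max(2,2\rk(H')+1)$,
\[\bigl|\E_n(H)-\alpha_{n,H'}\,\E_n(H_3)\bigr|\le(2|H|)^n\,q^{-(n-2)/4}.\]
\end{theorem}

\begin{theorem}\label{thm:moments}
Suppose that $9\nmid|H|$, and let $\epsilon>0$. For all sufficiently large $q$ prime to $2|H|$, we have as $n\to\infty$
\[\E_n(H)=\begin{cases}\alpha_{n,H}+O\bigl((q^n)^{-1/4+\epsilon}\bigr)&\text{if }3\nmid|H|,\\[2pt]
\alpha_{n,H}+\alpha_{n,H'}\,\beta_n\,q^{-n/6}+O\bigl((q^n)^{-1/4+\epsilon}\bigr)&\text{if }3\mid|H|.\end{cases}\]
The constants $\beta_n$ depend only on $q$ and $n$ modulo $6$, and they are not all zero.
\end{theorem}

The previous general exponent was $-1/(4r+6)+\epsilon$, with no secondary term \cite[Theorem 1.7]{Ma}. Theorem \ref{thm:moments} falls short of the function field part of \cite[Conjecture 1.8]{Ma} in two respects. It has an $\epsilon$, and it omits the groups with $9\mid|H|$. For those, Theorem \ref{thm:compare} reduces the problem to $3$-groups.

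\subsection{Method and related work}
We compare $\C[c_H^n]$ with its coinvariants, which form the ring of components $R$. The reason for excluding $3$ is a calculation on three strands: the fixed spaces of adjacent braid generators meet at an angle with cosine at most $1/\sqrt5<1/2$. This lets us compute the bar complexes of $R$ on a line and on a circle. Together they show that a minimal counterexample to the theorem is a sum of products with classes on three strands. We then regard those three strands as one thick strand, which produces a smaller counterexample.

The one-sided complex below is a form of the $\K$-complex of \cite{EVW}, which Randal-Williams \cite{RW} interpreted as a bar construction. Two-sided bar constructions are central in \cite{LL}, and Ma \cite{Ma} also uses two-sided complexes. Passing vanishing lines between iterated bar constructions is a technique of Galatius, Kupers and Randal-Williams \cite{GKRW}, and our use of a circle is modeled on Francis's description of the $\E_2$-cotangent complex \cite{Fra}. Wen \cite[Proposition 3.4]{Wen} uses a Koszul property to bound a one-sided complex for transpositions. The angle method is due to Dymara and Januszkiewicz \cite{DJ}, and was sharpened in \cite{Kas,GO}.

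\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:sharp}, fix $c_0$ and $H$ as in Theorem \ref{thm:main}, and let $m$ be the exponent of $H$. It suffices to work with complex coefficients.

\subsection{The braid action}
Identify $c_H$ with $H$, so that $a^b=2b-a$. The generator $\sigma_j$ sends $(a_j,a_{j+1})$ to $(a_{j+1},2a_{j+1}-a_j)$, so $\sigma_j^m$ acts trivially. On three strands we use the coordinates
\[x=a_2-a_1,\qquad y=a_3-a_2,\qquad d=a_1-a_2+a_3.\]
Here $d$ is the product of the three reflections. It is fixed by $B_3$, and
\begin{equation}\label{eq:sl2}
\sigma_1(x,y)=(x,y-x),\qquad\sigma_2(x,y)=(x+y,y).
\end{equation}

A pure braid determines words $w_1,\dots,w_n$ in the free group on $n$ letters such that it acts in every rack by $x_j\mapsto x_j^{w_j(x_1,\dots,x_n)}$. Put $G_0=G^0_{c_0}\times\Z/2\Z$. Let $\Gamma_n$ consist of the pure braids all of whose words $w_j$ are identically trivial on $G_0$.

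\begin{lemma}\label{lem:Gamma}
\begin{enumerate}
\item[(a)] $\Gamma_n$ is normal of finite index in $B_n$, and $\Gamma_{a+b}\cap(B_a\times B_b)=\Gamma_a\times\Gamma_b$.
\item[(b)] $\Gamma_n$ acts trivially on $c_0^n$. It induces the same permutation group on $c_H^n$ as $B_n$.
\item[(c)] The inclusion $\Gamma_3\times\Gamma_{n-3}\to\Gamma_n$ extends to a homomorphism $\Gamma_3\times\Gamma_{n-2}\to\Gamma_n$. In the coordinates $(x,y;d,a_4,\dots,a_n)\in H^2\times c_H^{n-2}$, the group $\Gamma_3$ acts only on $H^2$, and $\Gamma_{n-2}$ acts only on $c_H^{n-2}$, in the standard way.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $\Gamma_n$ is the kernel of the braid action for the finite rack $G_0\times G_0$ with $(g,z)^{(h,z')}=(g^h,zh)$. This gives (a), and the first claim of (b) is immediate from the definition.

Let $e$ be the exponent of $G_0$. The words of $\sigma_1^{2e}\in B_2$ are $x_j^{-e}(x_1x_2)^e$, so every $\sigma_j^{2e}$ lies in $\Gamma_n$. Since $\gcd(2e,m)=1$, the rest of (b) follows.

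For (c), replace the first strand of $\beta\in\Gamma_{n-2}$ by three parallel strands. The result commutes with $B_3$. Its words are $w_1,w_1,w_1,w_2,\dots,w_{n-2}$, evaluated at $(x_1x_2x_3,x_4,\dots,x_n)$. So it lies in $\Gamma_n$ and acts on $(d,a_4,\dots,a_n)$ as $\beta$ does. The word $w_1$ is trivial on $\Z/2\Z$, so it has even length. It therefore acts on $c_H$ by a translation, which fixes $x$ and $y$.
\end{proof}

Put $V=\C c_H$ and $T_n=V^{\otimes n}$. Let $R_n$ be the coinvariants of $B_n$ on $T_n$, and let $J_n=\ker(T_n\to R_n)$. Then $T_n=T_n^{B_n}\oplus J_n$. We will deduce Theorem \ref{thm:main} from the following.

\begin{theorem}\label{thm:vanish}
$H_i(\Gamma_n,J_n)=0$ for $n\ge2i+3$.
\end{theorem}

\subsection{Sequences of braid representations}\label{sec:category}
Let $G=H\rtimes\Z/2\Z$. A Yetter--Drinfeld module is a $G$-graded vector space with a right $G$-action that acts on degrees by conjugation. These have the braiding $\tau(u\otimes v)=v\otimes u^g$ for $v$ of degree $g$. The space $V$ is an example, and $\tau$ induces the braid action on $T_n$.

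Let $\mathcal M$ be the category of sequences $N=(N_n)_{n\ge0}$, where $N_n$ is a Yetter--Drinfeld module with an action of $B_n$. We call $n$ the \emph{grading}, and reserve \emph{degree} for homological degree. This category has the exact tensor product
\[(N\otimes N')_n=\bigoplus_{a+b=n}\C B_n\otimes_{B_a\times B_b}(N_a\otimes N'_b).\]
It is braided by $g\otimes u\mapsto g\beta_{a,b}^{-1}\otimes\tau(u)$, where $\beta_{a,b}$ is the positive braid exchanging the two blocks.

Concatenation makes $T=(T_n)$ an algebra in $\mathcal M$. It is commutative, because $\beta_{a,b}$ acts on $T_a\otimes T_b$ as $\tau$. The sequence $J$ is an ideal, and $R=T/J$ is a commutative algebra. We place $\C$ in grading $0$ and $V=T_1$ in grading $1$. Derived tensor products are computed by bar complexes.

These constructions have the following description in the plane. Regard $L=T_n$ as a local system on $\Conf_n$. A summand in grading $n$ of a tensor product of copies of $T$ and $R$ corresponds to disjoint discs, one for each factor, which together contain the $n$ points. The summand is
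\begin{equation}\label{eq:discs}
\Ind_B^{B_n}(L_{B'}),
\end{equation}
where $B$ is the group of braids supported in the discs, and $B'$ is the group of those supported in the discs labeled $R$. The braiding is parallel transport along a motion of the discs. Multiplication is the natural surjection obtained by merging adjacent discs.

In particular, any complex assembled from these objects and maps is, in grading $n$, the value at $L=T_n$ of an additive functor of $L$. We call the values at $T_n^{B_n}$ and $J_n$ its \emph{trivial} and \emph{nontrivial parts}. The trivial part does not change when $R$ is replaced by $T$.

For a bounded below complex $N$ in $\mathcal M$, write
\[\HH_i(N)_n=H_i(\Gamma_n,N_n)\]
for hyperhomology. If $N_n$ has no homology below some degree, then $\HH_*(N)_n$ also vanishes below that degree. Lemma \ref{lem:Gamma}(a), Shapiro's lemma and the K\"unneth formula give
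\begin{equation}\label{eq:kunneth}
\HH_*(N\otimes N')_n=\bigoplus_{a+b=n}\Ind_{B_a/\Gamma_a\times B_b/\Gamma_b}^{B_n/\Gamma_n}\HH_*(N)_a\otimes\HH_*(N')_b.
\end{equation}
We use this without comment to add up vanishing ranges. By Lemma \ref{lem:Gamma}(b), $\Gamma_n$ has no invariants or coinvariants on $J_n$. Since $J_0=J_1=0$ and $\Gamma_2\cong\Z$, we obtain
\begin{equation}\label{eq:low}
\HH_i(J)_n=0\qquad\text{if }i=0\text{ or }n\le2.
\end{equation}

\subsection{Two-sided complexes}
Let $F=\bigoplus_{j\ge0}V[1]^{\otimes j}$ be the free algebra in $\mathcal M$ on $V$ placed in degree $1$. For $P,P'\in\{T,R,\C\}$, consider the braided tensor product of algebras
\[D(P,P')=P\otimes F\otimes P'.\]
This is the tensor algebra over $S=P\otimes P'$ of the bimodule $W[1]$, where $W=P\otimes V\otimes P'$. The bimodule $W$ is free on $V$ from either side.

Multiplying $V$ into $P$ or into $P'$ gives two maps $W\to S$. They are bimodule maps because $P$ and $P'$ are commutative. Their difference extends to a derivation, which makes $D(P,P')$ a dg algebra. For any right module $N$ and left module $N'$ over $T$, put
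\[D(N,N')=N\otimes_TD(T,T)\otimes_TN'=N\otimes F\otimes N'.\]
This is exact in both variables.

\begin{lemma}\label{lem:tether}
The multiplication maps $D(T,N')\to N'$ and $D(N,T)\to N$ are quasi-isomorphisms. In particular $\C\dt_T\C\simeq F$.
\end{lemma}
\begin{proof}
Filtering $N'$ by grading reduces the first claim to $N'=\C$. For $n\ge1$, the degree $j$ term of $D(T,\C)_n$ is $\C[B_n/B_{n-j}]\otimes T_n$. The cosets index systems of $j$ disjoint tethers from the boundary of the disc to the marked points, and the differential is the alternating sum over omitting a tether. The tether complex is contractible, by a theorem of Damiolini; see \cite[Section 3]{HV}. The second claim is the mirror image.
\end{proof}

\begin{corollary}\label{cor:coset}
Let $\Sigma$ be a set of standard generators of $B_n$. The total complex of the cube $\Sigma'\mapsto\C[B_n/\langle\Sigma'\rangle]$, for $\Sigma'\subseteq\Sigma$, has homology only at $\Sigma'=\emptyset$.
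\end{corollary}
\begin{proof}
If $\Sigma$ contains all generators, this is the reduced bar complex of $T$ in grading $n$ for $H=0$. Its homology lies in degree $n$ by Lemma \ref{lem:tether}. In general the complex is induced from a tensor product of such complexes.
\end{proof}

This corollary is a case of Deligne's sphericity theorem \cite{Del}. We now put
\[\K=D(R,\C),\qquad D=D(R,R),\qquad\overline D=\ker(D\to R).\]
Lemma \ref{lem:tether} and the sequence $0\to J\to T\to R\to0$ give
\begin{equation}\label{eq:shift}
\K_{>0}\simeq D(J,\C)[1],\qquad\overline D\simeq D(R,J)[1],
\end{equation}
where $\K_{>0}$ is the part of positive grading.

Finally, a right module $M$ over the tensor algebra $A=D(P,P')$ has the standard resolution
\[0\to M\otimes_SW[1]\otimes_SA\to M\otimes_SA\to M\to0.\]
Here $W$ carries the zero differential, and the maps are chain maps because the differential of $A$ sends $W$ into $S$. As $A$ is free over $S$, for any left module $M'$ we obtain
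\begin{equation}\label{eq:cone}
M\dt_AM'\simeq\cone\bigl((M\otimes_SW)\dt_SM'[1]\longrightarrow M\dt_SM'\bigr).
\end{equation}

\section{Bar complexes of the ring of components}

\subsection{Angles between fixed spaces}
Let $e_1,e_2$ be the orthogonal projections onto subspaces $L_1,L_2$ of a finite-dimensional Hilbert space. Define $\cos(L_1,L_2)\ge0$ by letting its square be the largest eigenvalue of $e_2e_1e_2$ less than $1$, or $0$ if there is none. It vanishes when $e_1$ and $e_2$ commute.

\begin{lemma}\label{lem:angle}
In any finite-dimensional unitary representation of $\SL_2(\Z/m\Z)$, the fixed spaces of the upper and lower unipotent subgroups have cosine at most $1/\sqrt5$.
\end{lemma}
\begin{proof}
An irreducible representation and the two projections are tensor products over the primes dividing $m$. So it suffices to take $m$ a power of $p$ and show that $e_2e_1e_2$ has spectrum in $[0,1/p]\cup\{1\}$ on the regular representation.

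The image of $e_2$ is the space of functions on primitive vectors $v\in(\Z/m\Z)^2$. On this space, $e_2e_1e_2$ averages over $v+tw$, where $t\in\Z/m\Z$ is uniform and $w$ is uniform subject to $\det(v,w)=1$. The nonunits $t$ contribute an operator of norm at most $1/p$. When $t$ is a unit, $v+tw$ is uniform among the vectors not proportional to $v$ modulo $p$. So the units contribute a positive multiple of the adjacency operator of a complete multipartite graph, which is negative semidefinite on functions of mean zero.
\end{proof}

We use the following decomposition theorem of Grinbaum-Reizes and Oppenheim.

\begin{theorem}[{\cite[Theorem 2.6]{GO}}]\label{thm:GO}
Let $(L_t)_{t\in I}$ be finitely many subspaces of a finite-dimensional Hilbert space $L$. Suppose that the matrix with diagonal entries $1$ and off-diagonal entries $-\cos(L_t,L_{t'})$ is positive definite. Then there is a decomposition $L=\bigoplus_{\Sigma\subseteq I}L(\Sigma)$ such that $\bigcap_{t\in\Sigma'}L_t=\bigoplus_{\Sigma\supseteq\Sigma'}L(\Sigma)$ for all $\Sigma'\subseteq I$.
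\end{theorem}

\begin{corollary}\label{cor:split}
Let $(s_t)_{t\in I}$ be the half twists in $B_n$ along the edges of an embedded path, or of an embedded polygon with at least four sides. Let $L$ be a subrepresentation of $T_n$. Then there are spaces $L(\Sigma)$ such that the coinvariants satisfy
\[L_{\langle s_t\,:\,t\in\Sigma'\rangle}=\bigoplus_{\Sigma\supseteq\Sigma'}L(\Sigma),\]
and the quotient maps between them are the projections.
\end{corollary}
\begin{proof}
Half twists along disjoint edges commute. Those along adjacent edges are conjugate to the pair $\sigma_1,\sigma_2$, so \eqref{eq:sl2} and Lemma \ref{lem:angle} apply to them. Since $2/\sqrt5<1$, the matrix for the fixed spaces of the $s_t$ in $L^*$ is strictly diagonally dominant, hence positive definite. Apply Theorem \ref{thm:GO} and dualize.
\end{proof}

\subsection{The line and the circle}

\begin{proposition}\label{prop:line}
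In grading $n$, the complex $\C\dt_R\C$ has homology only in degree $n$.
\end{proposition}
\begin{proof}
The reduced bar complex has a term $\C[B_n/\langle\Sigma'\rangle]\otimes(T_n)_{\langle\Sigma'\rangle}$ in degree $n-|\Sigma'|$ for each set $\Sigma'$ of standard generators. By Corollary \ref{cor:split}, it is a direct sum of the complexes in Corollary \ref{cor:coset}.
\end{proof}

Now let $S=R\otimes R$ and $W=R\otimes V\otimes R$, and put
\[C_0=R\dt_SR,\qquad C_1=(R\otimes_SW)\dt_SR.\]

\begin{proposition}\label{prop:circle}
Let $n\ge5$ and $\delta\in\{0,1\}$. In grading $n$, the nontrivial part of $C_\delta$ has no homology below degree $n-1-\delta$.
\end{proposition}
\begin{proof}
The degree $l$ term of the unnormalized bar complex is
\[R\otimes V^{\otimes\delta}\otimes(R\otimes R)^{\otimes l}\otimes R.\]
We draw it as in Section \ref{sec:category}. The first $R$ is a disc at the top of a circle, and the last is a disc at the bottom. Each $R\otimes R$ gives one disc on the left side and one on the right. When $\delta=1$, the factor $V$ is a point at the center. The face maps merge neighboring discs along the circle.

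Put $\nu=n-\delta\ge4$. Place the outer points at the vertices of a regular $\nu$-gon, with half twists $s_t$ along its sides, $t\in\Z/\nu\Z$. Cutting the polygon along a nonempty set $Y$ of sides divides the vertices among discs. The corresponding module \eqref{eq:discs} is
\[\Phi(Y)=\C[B_n/B_Y]\otimes(J_n)_{B_Y},\qquad B_Y=\langle s_t:t\notin Y\rangle.\]
There are natural surjections $\Phi(Y)\to\Phi(Y')$ for $Y'\subseteq Y$.

Let $\mathcal X$ be the poset of integer intervals $[t,t']$ with $0\le t'-t\le\nu$, ordered by inclusion. Choosing the numbers of points in the $2l+2$ discs is the same as choosing an $l$-simplex of the nerve of $\mathcal X$, up to translation. The smallest interval is the top disc, and the complement of the largest is the bottom disc. The simplex carries the coefficient $\Phi(Y)$, where $Y$ is its set of endpoints modulo $\nu$, and the face maps omit an interval. Thus the nontrivial part of $C_\delta$ is the complex of coinvariants $C_*(\mathcal X,\Phi)_\Z$. Here $\Z$ translates the intervals and transports the coefficients by rotating the polygon. This action is free, so it suffices to show that $C_*(\mathcal X,\Phi)$ has no homology below degree $\nu-1$.

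For nonempty $Y$, consider the subposet of intervals with endpoints in $Y+\nu\Z$. Its points and minimal nontrivial intervals form a subdivided line, and those contained in any given interval form a segment. So this subposet is contractible by Quillen's Theorem A. The map sending a simplex to its set $Y$ is therefore homotopy cofinal, and
\[C_*(\mathcal X,\Phi)\simeq\bigoplus_{\emptyset\ne Y\subseteq\Z/\nu\Z}\Phi(Y)\bigl[|Y|-1\bigr],\]
the chain complex of a simplex with coefficients in $\Phi$.

We claim that the $s_t$ generate the whole image of $B_n$ in $\GL(T_n)$. For $\delta=0$ they generate $B_n$. For $\delta=1$, the group of braids that return the central point to itself is generated by the $s_t$ and a rotation normalizing them \cite{KP}. This group contains every $\sigma_j^2$, and $\sigma_j$ acts with odd order, so it has the same image as $B_n$. The image of $\langle s_t\rangle$ is then a normal subgroup containing a half twist, which proves the claim.

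Hence $J_n$ has no coinvariants under all the $s_t$ together. By Corollary \ref{cor:split}, $\Phi$ is a direct sum of systems equal to $\C[B_n/B_Y]$ for $Y\supseteq Y_0$ and to zero otherwise, where each $Y_0$ is \emph{nonempty}. The twists $s_t$ with $t\notin Y_0$ are then conjugate to a set of standard generators. By Corollary \ref{cor:coset}, homology occurs only at $Y=\Z/\nu\Z$, which is in degree $\nu-1$.
\end{proof}

\section{Proof of the homological theorems}

\subsection{The one-sided complex}

\begin{proposition}\label{prop:one}
\begin{enumerate}
\item[(a)] For $n>0$, we have $\HH_j(\C\dt_\K\C)_n=0$ unless $j\ge n\ge3$.
\item[(b)] For $n\ge4$, we have $\HH_j(D(J,\C))_n=0$ when $j<n/2$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eq:cone}, $\C\dt_\K\C$ is the cone of a map $V[1]\otimes(\C\dt_R\C)\to\C\dt_R\C$. By Proposition \ref{prop:line}, it has no homology below degree $n$ in grading $n$. By \eqref{eq:low} and \eqref{eq:shift}, $\HH_*(\K)$ vanishes in gradings $1$ and $2$, and so the same holds for the bar complex of $\K$. This proves (a).

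Next we show by induction on $n$ that $\HH_j(\K)_n=0$ for $j<2n/3$. We may assume $n\ge3$, so that $j+1<n$. The reduced bar complex of $\K$ contains the subcomplex $\K_{>0}[1]$. In grading $n$, the quotient is filtered by the complexes $(\K_{>0}[1])^{\otimes l}$ with $l\ge2$. By induction their hyperhomology lies in degrees at least $2n/3+2>j+2$. Hence $\HH_j(\K)_n$ injects into $\HH_{j+1}(\C\dt_\K\C)_n$, which is zero by (a).

By \eqref{eq:shift}, $\HH_j(D(J,\C))_n$ now vanishes unless $j\ge\lceil2n/3\rceil-1$. This bound is at least $n/2$ for $n\ge4$.
\end{proof}

\subsection{The two-sided complex}

\begin{proposition}\label{prop:two}
$\HH_i(D(R,J))_n=0$ for $n\ge2i+3$.
\end{proposition}
\begin{proof}
By \eqref{eq:shift}, we must show that $\HH_j(\overline D)_n=0$ for $j<n/2$. This holds for $j\le1$, since $\HH_0(D(R,J))$ is a quotient of $\HH_0(R\otimes J)=0$. That settles $n\le4$. Let $n\ge5$, and assume the statement in smaller gradings.

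We first show that $E=R\dt_D\overline D$ has no homology below degree $n-2$ in grading $n$. Its trivial part is acyclic: there we may replace $R$ by $T$, and $D(T,T)\to T$ is a quasi-isomorphism. For the nontrivial part, use the triangle
\[E\longrightarrow R\longrightarrow R\dt_DR\simeq\cone(C_1[1]\to C_0),\]
where the equivalence is \eqref{eq:cone}. The nontrivial part of $R$ is zero. That of the cone has no homology below degree $n-1$, by Proposition \ref{prop:circle}. This proves the assertion, and in particular $\HH_j(E)_n=0$ for $j<n/2$.

The algebra $D$ is free over its right-hand copy of $R$, and $D\otimes_R\C=\K$. Hence $R\dt_D\K\simeq R\dt_R\C=\C$, and so
\[R\dt_D\C\simeq\C\dt_\K\C.\]
Now filter $E_n$ by the grading of $\overline D$. The graded pieces are $(\C\dt_\K\C)_a\otimes\overline D_{n-a}$, and the piece with $a=0$ is a subcomplex equivalent to $\overline D_n$. By Proposition \ref{prop:one}(a) and induction, the other pieces have hyperhomology only for $a\ge3$, and only in degrees at least
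\[a+\frac{n-a}2\ge\frac{n+3}2.\]
So for $j<n/2$, the group $\HH_j(\overline D)_n$ injects into $\HH_j(E)_n=0$.
\end{proof}

\subsection{Thickening a strand}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
We induct on $n$. By \eqref{eq:low} we may assume $i\ge1$, so $n\ge5$. Consider the exact sequence
\[0\to D(J,J)\to D(T,J)\to D(R,J)\to0.\]
The middle term is quasi-isomorphic to $J$. So Proposition \ref{prop:two} shows that multiplication $\HH_i(D(J,J))_n\to\HH_i(J)_n$ is surjective.

Filter $D(J,J)_n$ by the grading of the second $J$. The graded pieces are $D(J,\C)_a\otimes J_{n-a}$. For $a\ge4$, Proposition \ref{prop:one}(b) and induction place their hyperhomology in degrees at least
\[\frac a2+\frac{n-a-2}2=\frac{n-2}2>i.\]
The pieces with $a\le3$ form a subcomplex, with terms
\[J_3\otimes J_{n-3},\qquad J_2\otimes V[1]\otimes J_{n-3},\qquad J_2\otimes J_{n-2}.\]
The last two have no hyperhomology, by \eqref{eq:low}. Hence $\HH_i(J_3\otimes J_{n-3})\to\HH_i(J)_n$ is surjective. By \eqref{eq:kunneth} and \eqref{eq:low}, the target is spanned by the $B_n$-translates of the images of the products
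\begin{equation}\label{eq:product}
H_j(\Gamma_3,J_3)\otimes H_{i-j}(\Gamma_{n-3},J_{n-3})\longrightarrow H_i(\Gamma_n,J_n)\subseteq H_i(\Gamma_n,T_n),\qquad j\ge1.
\end{equation}

It remains to show that these products vanish. As vector spaces, $T_3=\C[H^2]\otimes V$ and $V\otimes J_{n-3}\subseteq J_{n-2}$. By Lemma \ref{lem:Gamma}(c), $T_n=\C[H^2]\otimes T_{n-2}$ as a representation of $\Gamma_3\times\Gamma_{n-2}$. So \eqref{eq:product} factors through
\[H_j(\Gamma_3,\C[H^2])\otimes H_{i-j}(\Gamma_{n-2},J_{n-2}).\]
Since $n-2\ge2(i-j)+3$, the second factor is zero by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:Gamma}(b), every $B_n$-orbit in $c_0^n\times c_H^n$ is a product $O_0\times O$ of orbits. The map $\C[O_0\times O]\to\C[O_0]$ is split, and its kernel is a summand of $\C[O_0]\otimes J_n$. For $n\ge2i+3$, Theorem \ref{thm:vanish} gives
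\[H_i(B_n,\C[O_0]\otimes J_n)=\bigl(\C[O_0]\otimes H_i(\Gamma_n,J_n)\bigr)_{B_n/\Gamma_n}=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:line}]
Part (a) is the case where $c_0$ is a point. It identifies $H_i(\Hur^{c_H}_n)$ with $R_n\otimes H_i(\Conf_n)$, compatibly with stabilization. The map $U\colon R_n\to R_{n+2}$ is an isomorphism for $n\ge2\rk(H)+1$ by \cite[Theorem 6.1]{Ma}, and the rational homology of $\Conf_n$ is stable for $n\ge2$. This gives (b). For (c), take $H=(\Z/m\Z)^n$. The standard basis is a point of $c_H^n$ with stabilizer $B_n[m]$.
\end{proof}

\subsection{Optimality}\label{sec:sharp}
We use holomorphic forms built from theta series of binary quadratic forms, of the kind studied by Weissauer \cite{Wei}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Put $g=i$ and $\Lambda=\frac1{\sqrt{-7}}+\Z\bigl[\frac{1+\sqrt{-7}}2\bigr]\subset\C$. On the Siegel upper half-space of genus $g$, define
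\[\omega=\sum_{x\in\Lambda^g}\exp\bigl(2\pi\sqrt{-1}\,\bar x^{\mathsf T}\tau x\bigr)\,(d\tau\,x)_1\wedge\dots\wedge(d\tau\,x)_g.\]
This form is closed, because $\bar x^{\mathsf T}d\tau\,x$ is a linear combination of the $(d\tau\,x)_j$.

Its coefficients form a theta series for a coset of an even lattice of rank $2$ and level $7$, with the pluriharmonic coefficient $x^{\otimes g}$. By the theta transformation formula \cite{Fre}, this series is modular of weight $\det\otimes\operatorname{Sym}^g$ for the principal congruence subgroup $\Sp_{2g}(\Z)[7]$. If $M$ is the automorphy factor of $\gamma$, then $d(\gamma\tau)=(M^{\mathsf T})^{-1}d\tau\,M^{-1}$. It follows that $\omega$ is invariant, and so it defines a class in $H^g(\Sp_{2g}(\Z)[7],\C)$. We pull this class back to $B_n[7]$ along the monodromy of the hyperelliptic curves of genus $g$.

On diagonal matrices, $\omega$ restricts to $\bigwedge_j\vartheta(\tau_{jj})\,d\tau_{jj}$, where
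\[\vartheta(z)=\sum_{x\in\Lambda}x\exp\bigl(2\pi\sqrt{-1}\,|x|^2z\bigr).\]
This is a cusp form of weight $2$. It is nonzero, since $1/\sqrt{-7}$ is the only element of $\Lambda$ of norm $1/7$. So it has a nonzero period on every finite index subgroup of $\SL_2(\Z)[7]$.

Nested circles around the first $3,5,\dots,2g-1$ branch points lift to curves cutting the hyperelliptic curve into $g$ pieces of genus one. Repeatedly tripling a strand, as in Lemma \ref{lem:Gamma}(c), gives $g$ commuting copies of the pure braid group on three strands, one for each piece. A finite index subgroup of the $j$th copy maps onto a finite index subgroup of the $j$th diagonal $\SL_2(\Z)$. We can therefore choose commuting elements $\gamma_1,\dots,\gamma_g\in B_n[7]$, one in each of these subgroups, on which $\vartheta$ has nonzero period. On the torus they define, $\omega$ evaluates to the product of these periods. Thus our class is nonzero.

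It does not come from $B_n$. For $g\ge2$ we have $H^g(B_n,\C)=0$. For $g=1$ our class vanishes on $\sigma_1^7$, since $\vartheta$ is cuspidal, whereas the generator of $H^1(B_n,\C)$ does not.
\end{proof}

\section{Applications to Cohen--Lenstra moments}

\subsection{Removing the part prime to $3$}
We now allow any $H=H_3\times H'$ of odd order. The passage from homology to moments follows \cite[Sections 7--8]{EVW} and \cite[Section 5]{LL}.

\begin{proof}[Proof of Theorem \ref{thm:compare}]
Let $X_H\to\Conf_n$ be the finite \'etale cover over $\Z[1/2|H|]$ parametrizing geometrically connected \'etale $H$-torsors on the complete curve $y^2=f(t)$, with a trivialization at each point at infinity. Class field theory gives
\[\#X_H(\F_q)=|H|^\delta(q^n-q^{n-1})\,\E_n(H),\]
where $\delta=0$ for odd $n$ and $\delta=1$ for even $n$. Over $\C$, the cover $X_H$ is a union of components of $\Hur^{c_H}_n$. It corresponds to the generating tuples whose product is a fixed reflection for odd $n$, and $1$ for even $n$.

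For $n\ge2\rk(H')+1$, the geometric components of $X_{H'}$ are in bijection with $\wedge^2H'$, by pushing forward the symplectic form \cite[Proposition 6.3]{Ma}. By the Weil pairing, Frobenius acts on this invariant as multiplication by $q^{\pm1}$. So it fixes exactly $\kappa=|(\wedge^2H')[q-1]|$ components.

We have $X_H=X_{H_3}\times_{\Conf_n}X_{H'}$. Consider the finite \'etale cover
\[X_H\longrightarrow X_{H_3}\times\pi_0(X_{H'}).\]
It is a bijection on geometric components, as we saw in the proof of Theorem \ref{thm:main}. By that theorem with $c_0=c_{H_3}$, it is an isomorphism on rational homology in degrees below $(n-2)/2$. The same holds over $\overline\F_q$ by the comparison theorem \cite[Proposition 7.7]{EVW}.

Pullback on compactly supported $\ell$-adic cohomology is injective. By Poincar\'e duality, its cokernel lies in degrees at most $2n-(n-2)/2$. The cokernel has dimension at most $(2|H|)^{n-1}$, because $\Conf_n$ is homotopy equivalent to a complex with $2^{n-1}$ cells and $X_H$ has degree at most $|H|^{n-1}$. The trace formula and Deligne's bounds now give
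\[\bigl|\#X_H(\F_q)-\kappa\,\#X_{H_3}(\F_q)\bigr|\le(2|H|)^{n-1}q^{n-(n-2)/4}.\]
Divide by $|H|^\delta(q^n-q^{n-1})$.
\end{proof}

\subsection{The secondary term}
The case $H=\Z/3\Z$ is the function field analogue of a theorem of Taniguchi and Thorne \cite{TT}. We give a short proof, adapting their sieve.

\begin{proposition}\label{prop:three}
Let $q$ be prime to $6$. There are constants $a_n$ of period $2$ and $\beta_n$ of period $6$, with the $\beta_n$ not all zero, such that for every $\epsilon>0$
\[\E_n(\Z/3\Z)=a_n+\beta_nq^{-n/6}+O\bigl((q^n)^{-1/4+\epsilon}\bigr).\]
\end{proposition}

Let $k=\F_q(t)$, with adele ring $\mathbb A$, and write $|d|=q^{\deg d}$ for $d\in\F_q[t]$. Let $\mathcal V$ be the space of binary cubic forms, with the twisted action of $\GL_2$ for which $\disc(gx)=\det(g)^2\disc(x)$. For a Schwartz--Bruhat function $\Phi$ on $\mathcal V(\mathbb A)$, put
\[\mathcal Z(s,\Phi)=\int_{\GL_2(\mathbb A)/\GL_2(k)}|\det g|^{2s}\sum_{x\in\mathcal V(k),\ \disc x\ne0}\Phi(gx)\,dg.\]
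We use three results of Wright and of Datskovsky and Wright \cite{Wri,DW}.
\begin{enumerate}
\item[(i)] The integral converges absolutely for $\Re s>1$. It continues meromorphically and satisfies $\mathcal Z(s,\Phi)=\mathcal Z(1-s,\widehat\Phi)$. It becomes entire after multiplication by
\[\Pi(s)=(1-q^{2-2s})(1-q^{5-6s})(1-q^{1-6s})(1-q^{-2s}).\]
\item[(ii)] Let $\Phi$ be invariant under the standard maximal compact subgroup. Then the residue at $s=5/6$ is a nonzero constant times the value at $1/3$ of the Tate integral of the function $x_1\mapsto\int\Phi(x_1,x_2,x_3,x_4)\,dx_2\,dx_3\,dx_4$.
\item[(iii)] Let $\Phi=\Phi_\infty\otimes\Phi_f$, where $\Phi_f$ is supported on integral forms and invariant under the integral points of $\GL_2$. Then, for certain constants $c_A>0$,
\[\mathcal Z(s,\Phi)=\sum_Ac_A\int_{\mathcal V_A}\Phi_\infty(x)|\disc x|_\infty^{s-1}dx\sum_{\OO\otimes k_\infty\cong A}\frac{\Phi_f(\OO)}{|\Aut\OO|}\,|\disc\OO|^{-s}.\]
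Here $A$ runs over the \'etale cubic $k_\infty$-algebras, $\mathcal V_A$ is the corresponding open orbit, and $\OO$ runs over the cubic rings over $\F_q[t]$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:three}]
We first record the usual tail estimate. For cubefree $d$,
\begin{equation}\label{eq:tail}
\sum_{\OO:\ d^2\mid\disc\OO\ne0}|\disc\OO|^{-1-\epsilon}\ll|d|^{-2+\epsilon}.
\end{equation}
To see this, write $\disc\OO=\disc(\OO_K)f^2h^2$. Here $K$ is the quadratic resolvent, $f$ is the product of the totally ramified primes, and $h$ is the index in the maximal order. Then $d\mid fh$. By class field theory, there are $O(|f|^\epsilon\,|\Cl(\OO_K)[3]|)$ maximal orders with given $K$ and $f$. The sum of $|\Cl(\OO_K)[3]|\,|\disc\OO_K|^{-1-\epsilon}$ counts cubic rings, so it converges by (i) and (iii). Finally, for a prime $v$, a maximal order has $O(|v|^{\lfloor j/3\rfloor})$ suborders of index $v^j$ \cite{DW}. Hence those of index divisible by $v$ or $v^2$ contribute a local factor $O(|v|^{-2})$ or $O(|v|^{-4})$, respectively. Summing over $K$, $f$ and $h$ gives \eqref{eq:tail}.

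Let $\Psi_v$ be the indicator function of the $v$-integral forms with $v^2\mid\disc$. We bound its Fourier transform, taken with respect to the invariant alternating pairing and normalized so that the lattice of integral forms is self-dual. Write $(j_1,j_2,j_3,j_4)$ for the lattice of forms whose coefficients have at least these valuations.

A primitive form with $v\mid\disc$ has a unique multiple root $P$ modulo $v$. Move $P$ to $(1:0)$. Then $v^2\mid\disc$ exactly when the form lies in $(2,1,0,0)\cup(1,1,1,0)$. Hence, in coordinates adapted to each $P$,
\[\Psi_v=\mathbf1_{(1,1,1,1)}+\sum_P\bigl(\mathbf1_{(2,1,0,0)}+\mathbf1_{(1,1,1,0)}-\mathbf1_{(2,1,1,0)}-\mathbf1_{(1,1,1,1)}\bigr).\]
The function $y\mapsto\widehat\Psi_v(v^{-2}y)$ is supported on integral forms, and it is $O(|v|^{-2})$ everywhere. For primitive $y$, only the first and third terms of the sum contribute. These lattices have volumes $|v|^{-3}$ and $|v|^{-4}$. Their duals, scaled by $v^2$, are $(2,2,1,0)$ and $(2,1,1,0)$. In both cases $P$ must be a triple root of $y$, so at most one $P$ contributes. Therefore
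\begin{equation}\label{eq:fourier}
|\widehat\Psi_v(v^{-2}y)|\ll|v|^{-2}\mathbf1_{v\mid y}+|v|^{-3}\mathbf1_{v^4\mid\disc y}+|v|^{-4}\mathbf1_{v^2\mid\disc y}.
\end{equation}

Fix $e\in\{0,1\}$ and put $A=k_\infty\times k_\infty[z]/(z^2-t^e)$. Let $\Phi_\infty$ be the indicator function of one orbit of the maximal compact subgroup in $\mathcal V_A$. Its local integral in (iii) is a nonzero monomial in $q^{-s}$. For monic squarefree $d$, let $\Phi_d$ have the factor $\Phi_\infty$ at infinity, the factor $\Psi_v$ at each $v\mid d$, and the indicator of the integral forms elsewhere.

On $\Re s=1+\epsilon$, we have $\mathcal Z(s,\Phi_d)\ll|d|^{-2+\epsilon}$ by \eqref{eq:tail}. On $\Re s=-\epsilon$ we use the functional equation. Dilating the support of a test function by $v^{-1}$ multiplies $\mathcal Z(1+\epsilon,-)$ by $|v|^{4+4\epsilon}$. By this and \eqref{eq:tail}, each term of \eqref{eq:fourier} contributes a factor $O(|v|^{-6+\epsilon})$, while the dilation by $v^{-2}$ contributes $|v|^{8+8\epsilon}$. So $\mathcal Z(s,\Phi_d)\ll|d|^{2+O(\epsilon)}$ on this line. The three lines theorem gives
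\[\Pi(s)\mathcal Z(s,\Phi_d)\ll|d|^{2-4\Re s+O(\epsilon)}\qquad(-\epsilon\le\Re s\le1+\epsilon).\]
Consequently $\sum_d\mu(d)\mathcal Z(s,\Phi_d)$ continues meromorphically to $\Re s>3/4$. Its poles there are at most simple, and they satisfy $q^{2s}=q^2$ or $q^{6s}=q^5$. By (ii), its residue at $5/6$ is a nonzero multiple of $\zeta_k(1/3)$ times an absolutely convergent product of positive local integrals. So this residue is nonzero.

By (iii), up to a monomial this series counts the cubic rings of type $A$ with squarefree discriminant, weighted by $1/|\Aut|$. Their discriminants are the monic squarefree $f$ with $\deg f\equiv e\pmod2$. Let $f$ be nonconstant and put $K=k(\sqrt f)$. The rings with discriminant $f$ are $\F_q[t]\times\OO_K$, of weight $1/2$, and one maximal order in a cubic field for each index $3$ subgroup of $\Cl(\OO_K)$. Their total weight is
\[\tfrac12\bigl(1+\#\Surj(\Cl(\OO_K),\Z/3\Z)\bigr).\]
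Extracting the coefficient of $q^{-ns}$ and dividing by $q^n-q^{n-1}$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moments}]
Take $q$ with $q^\epsilon\ge2|H|$. If $H_3=0$, then $\E_n(H_3)=1$, and the claim is Theorem \ref{thm:compare}. Suppose that $H_3=\Z/3\Z$. For large $q$ we have $\E_n(\Z/3\Z)-\alpha_{n,\Z/3\Z}\to0$ by \cite[Theorem 1.2.1]{LL}, so $a_n=\alpha_{n,\Z/3\Z}$ in Proposition \ref{prop:three}. Since $\alpha_{n,H}=\alpha_{n,H'}\alpha_{n,\Z/3\Z}$, the claim again follows from Theorem \ref{thm:compare}.
\end{proof}

\begin{thebibliography}{GKRW}

\bibitem[DW]{DW} B. Datskovsky and D. J. Wright, \emph{The adelic zeta function associated to the space of binary cubic forms. II: Local theory}, J. Reine Angew. Math. 367 (1986).

\bibitem[Del]{Del} P. Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. 17 (1972).

\bibitem[DJ]{DJ} J. Dymara and T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).

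\bibitem[EVW]{EVW} J. S. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

\bibitem[Fra]{Fra} J. Francis, \emph{The tangent complex and Hochschild cohomology of $\mathcal E_n$-rings}, Compos. Math. 149 (2013).

\bibitem[Fre]{Fre} E. Freitag, \emph{Singular modular forms and theta relations}, Lecture Notes in Math. 1487, Springer, 1991.

\bibitem[GKRW]{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem[GO]{GO} Z. Grinbaum-Reizes and I. Oppenheim, \emph{Curvature criterion for vanishing of group cohomology}, arXiv:1912.05839.

\bibitem[HV]{HV} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).

\bibitem[Kas]{Kas} M. Kassabov, \emph{Subspace arrangements and property T}, arXiv:0911.1983.

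\bibitem[KP]{KP} R. P. Kent IV and D. Peifer, \emph{A geometric and algebraic description of annular braid groups}, Internat. J. Algebra Comput. 12 (2002).

\bibitem[LL]{LL} A. Landesman and I. Levy, \emph{The Cohen--Lenstra moments over function fields via the stable homology of non-splitting Hurwitz spaces}, arXiv:2410.22210.

\bibitem[Ma]{Ma} Z. Y. Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\F_q[t]$}, arXiv:2611.23721.

\bibitem[RW]{RW} O. Randal-Williams, \emph{Homology of Hurwitz spaces and the Cohen--Lenstra heuristic for function fields}, S\'eminaire Bourbaki, Ast\'erisque 422 (2020).

\bibitem[TT]{TT} T. Taniguchi and F. Thorne, \emph{Secondary terms in counting functions for cubic fields}, Duke Math. J. 162 (2013).

\bibitem[Wei]{Wei} R. Weissauer, \emph{Vektorwertige Siegelsche Modulformen kleinen Gewichtes}, J. Reine Angew. Math. 343 (1983).

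\bibitem[Wen]{Wen} H. Wen, \emph{The rational Picard group of simple Hurwitz spaces}, arXiv:2611.37988.

\bibitem[Wri]{Wri} D. J. Wright, \emph{The adelic zeta function associated to the space of binary cubic forms. I: Global theory}, Math. Ann. 270 (1985).

\end{thebibliography}
\end{document}
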